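\documentclass{amsart}
\usepackage{amsthm,amssymb,amsfonts,mathtools}
\usepackage[margin=1.0in]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\fp}{\mathbb{F}_p}
\newcommand{\zp}{\Z_p}
\newcommand{\one}{\mathbf{1}}
\newcommand{\mc}{\mathcal}
\DeclareMathOperator{\cok}{cok}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[Random matrices on expanders of bounded degree]{Random matrices on expanders of bounded degree and the Cohen--Lenstra distribution}
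\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Take any sequence of bipartite expanders of fixed degree $d\ge5$, with $n$ vertices on each side and girth at least $5\log_2\log n$, and put independent random signs on the edges. We prove that the cokernel of the resulting $n\times n$ matrix converges to the Cohen--Lenstra distribution at every sufficiently large prime. In particular, the matrix is nonsingular with probability tending to one. If the entries take three or more values, the same holds for all $d\ge3$. For signs on Ramanujan graphs of large fixed degree and such girth, we obtain every odd prime. The girth condition is optimal up to a constant factor. The proof does not compute the moments of the cokernel. We show that kernel vectors modulo $p$ occupy more than half of the coordinates, and that this forces random submatrices of the inverse matrix to be asymptotically Haar-random.
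\end{abstract}
\maketitle

\section{Introduction}\label{Sec1}

Cohen and Lenstra \cite{CL84} predicted that, for an odd prime $p$, the Sylow $p$-subgroup of the class group of a random imaginary quadratic field is isomorphic to a given finite abelian $p$-group $H$ with probability
$$
\frac{c_p}{|\Aut(H)|},\qquad c_p:=\prod_{i=1}^{\infty}(1-p^{-i}).
$$
These numbers sum to one. For random $n\times n$ matrices $X_n$ over $\zp$, we say that $\cok(X_n)$ \emph{converges to CL} if $\bP(\cok(X_n)\cong H)$ tends to this value for every $H$. The basic result linking the prediction to random matrices is the following.

\begin{thm}[Friedman--Washington \cite{FW89} for Haar-random entries, Wood \cite{Woo19} in general]\label{thm:FW}
Fix $\epsilon>0$. If the entries of $X_n$ are independent, and each lies in any given class modulo $p$ with probability at most $1-\epsilon$, then $\cok(X_n)$ converges to CL.
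\end{thm}

Kang, Lee and Yu \cite{KLY24} asked how much of this randomness is needed. They fixed a set of entries to be zero and studied the patterns for which convergence survives. For Haar-random entries they showed that an average column must keep $\log_pn+\omega(1)$ random entries \cite[Theorem 4.1]{KLY24}, and they gave patterns of logarithmic degree that work. M\'esz\'aros \cite{Mes24} found the exact threshold for Haar-random band matrices. Jang, Kaplan, Lee and Yu \cite{JKLY26} settled general stair-shaped patterns with Haar-random entries, and Rajagopal \cite{Raj26} treated general entries in a band of width $(\log n)^{1+\delta}$.

The logarithm comes from columns that vanish modulo $p$. This obstruction disappears when the entries are units, for instance random signs. The example with very few random signs in \cite[Theorem 1.6]{KLY24} is, however, a dense block of growing size padded with a unit diagonal, so it reduces to Theorem \ref{thm:FW}. One would like to know whether the Cohen--Lenstra distribution is the general rule for well-connected patterns of \emph{bounded} degree.

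There are important results in bounded degree when the pattern itself is random. M\'esz\'aros \cite{Mes20} proved that the sandpile groups of random $d$-regular digraphs converge to CL for $d\ge3$. The nonsingularity of random regular graphs and digraphs of fixed degree was established by Huang \cite{Hua21}, M\'esz\'aros \cite{Mes20}, and Nguyen and Wood \cite{NW18}, in each case by working modulo a prime. Earlier, Cook \cite{Coo17} had treated randomly signed random regular digraphs of degree at least $C\log^2n$. The proofs in fixed degree rest on exact averages over all graphs, and so they say nothing about a given graph.

\subsection{Main results}\label{Sub11}

A \emph{pattern} is a regular bipartite graph $\Gamma$ with $n$ vertices on each side, called \emph{rows} and \emph{columns}. For $h>0$, it is an \emph{$h$-expander} if every set $S$ contained in one side has a neighborhood of size
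$$
|N(S)|\ge|S|+h\min(|S|,n-|S|).
$$
Every family of fixed degree with a uniform spectral gap has this property for some $h$ (see Section \ref{Sec6}).

For a finite set $\Xi$ of nonzero integers, let $X(\Gamma,\Xi)$ be the $n\times n$ matrix whose entries on the edges of $\Gamma$ are independent and uniform in $\Xi$, and whose other entries are zero. Our sequences of patterns are deterministic, and $n$ may run through any infinite set of positive integers.

\begin{thm}\label{thm:main}
Let $h>0$, and suppose that either $|\Xi|=2$ and $d\ge5$, or $|\Xi|\ge3$ and $d\ge3$. There is $p_0=p_0(d,h,\Xi)$ with the following property. Let $\Gamma_n$ be any sequence of $d$-regular $h$-expanders of girth at least $5\log_2\log n$, and let $X_n=X(\Gamma_n,\Xi)$. Then for every prime $p\ge p_0$ and every finite abelian $p$-group $H$,
$$
\lim_{n\to\infty}\bP\big(\zp^n/X_n\zp^n\cong H\big)=\frac{1}{|\Aut(H)|}\prod_{i=1}^{\infty}(1-p^{-i}).
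$$
\end{thm}

The limit is a probability measure on finite groups. A single prime therefore gives an analogue, for a prescribed graph, of the nonsingularity theorem for random regular graphs.

\begin{cor}\label{cor:main}
In the setting of Theorem \ref{thm:main}, $\bP(\det X_n=0)\to0$.
\end{cor}

For $\Xi=\{\pm1\}$, this says that zero is with high probability not a new eigenvalue of a random double cover of $\Gamma_n$. Both statements apply to the bipartite Ramanujan graphs of Lubotzky, Phillips and Sarnak \cite{LPS88}, which have degree at least $6$ and logarithmic girth. We know of no earlier proof of either statement for an explicit family of expanders of bounded degree.

For good spectral expanders of large degree, the restriction on $p$ can be removed.

\begin{thm}\label{thm:odd}
There is an absolute constant $d_0$ such that the following holds for every fixed $d\ge d_0$. Let $\Gamma_n$ be $d$-regular patterns of girth at least $5\log_2\log n$, whose biadjacency matrices have second singular value at most $d/\log d$. Let $|\Xi|\ge2$, and let $p$ be any prime modulo which the elements of $\Xi$ are distinct and nonzero. Then the cokernel of $X(\Gamma_n,\Xi)$ over $\zp$ converges to CL. In particular, for random signs this holds at every odd prime.
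\end{thm}

The girth condition has the right order of magnitude.

\begin{prop}\label{prop:girth}
There are $c,h>0$ and a sequence of $6$-regular $h$-expanders $\Gamma_n$ of girth at least $c\log\log n$ such that $\bP(\det X(\Gamma_n,\{\pm1\})=0)\to1$.
\end{prop}

The usual route to such theorems is Wood's moment method, and here it meets a basic difficulty. Our matrices contain only $O(n)$ random bits. A single choice of the entries with corank $\epsilon n$ modulo $p$ would make the $(\Z/p\Z)^k$-moment exponentially large for large $k$, and we have no way to exclude such a choice. We take a different route, in two parts.

The first part is a general criterion (Theorem \ref{thm:criterion}). If the vectors killed modulo $p$ by all but a few random rows or columns have more than $(1/2+\kappa)n$ nonzero coordinates, then the cokernel converges to CL. To prove it, we sample entries of the inverse matrix and obtain an exchangeable array. Changing one entry of the matrix changes the inverse by a matrix of rank one. We show that invariance under these changes, together with the Aldous--Hoover theorem, forces the array to be Haar-random. Other approaches that avoid moments, for dense matrices, are due to Maples \cite{Map13} and Shen \cite{She26}, and they also rely on kernel vectors not being sparse. Our last step uses the Markov chain of corners of a Haar-random matrix, on which see \cite{Lvo26}.

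The second part verifies the criterion. A version of L\"uck's approximation argument \cite{Luc94} shows that subspaces of the kernel with restricted support have small dimension. Sparse vectors are then excluded by covering their supports with few sets, in the spirit of Sapozhenko's containers \cite{Sap87}. For vectors of linear weight, we compare the gain from resampling some rows with the cost of setting as many random coordinates to zero. The latter operation is the pinning used in \cite{CEGHR23}, and counting by survival probabilities is as in \cite{KS96}.

\subsection{Future work}\label{Sub12}

We do not settle the case of random signs in degrees $3$ and $4$. There our count does not reach the weight $n/2$ that the criterion requires. We also do not know whether Theorem \ref{thm:main} holds at small odd primes for arbitrarily weak expanders, and the proof gives no rate of convergence. A symmetric version of the criterion would be needed for non-bipartite graphs and for sandpile groups.

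\subsection{Outline of the paper}\label{Sub13}

Section \ref{Sec2} contains three preliminary lemmas, and Section \ref{Sec3} proves the criterion. Theorems \ref{thm:main} and \ref{thm:odd} are proved in Sections \ref{Sec4} and \ref{Sec5}. Section \ref{Sec6} gives the construction for Proposition \ref{prop:girth}.

\section{Preliminaries}\label{Sec2}

\subsection{Notation and terminology}\label{Sub21}

\begin{itemize}
\item A square matrix over $\zp$ is called \emph{invertible} if it is invertible modulo $p$. Its kernel and corank are those of its reduction modulo $p$.
\item The \emph{weight} of $x\in\fp^n$ is $|\supp x|$. The support of a subspace is the union of the supports of its elements. Row $i$ of $X$ \emph{kills} $x$ if $(Xx)_i=0$ in $\fp$.
\item The standard basis vectors are $e_1,\dots,e_n$, and $\log$ is the natural logarithm. An event holds \emph{with high probability} if its probability tends to $1$ as $n\to\infty$.
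\end{itemize}

\subsection{Exposing rows}

\begin{lem}\label{lem:LO}
Suppose that $|\Xi|\ge2$ and that the elements of $\Xi$ are distinct modulo $p$. Let $k\ge1$, let $\xi_1,\dots,\xi_k$ be independent and uniform in $\Xi$, and let $x_1,\dots,x_k\in\fp^\times$. Then $\rho:=\bP(\sum\xi_ix_i=0)$ satisfies the following.
\begin{enumerate}
\item $\rho\le1/|\Xi|$.
\item If $|\Xi|=2$ and $p>k$, then $\rho\le2^{-k}\binom{k}{\lfloor k/2\rfloor}$.
\item $\rho\le1/p+k^{-1/2}$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), condition on $\xi_2,\dots,\xi_k$. Part (2) follows from a theorem of Griggs \cite{Gri93}: for $p>k$, at most $\binom{k}{\lfloor k/2\rfloor}$ of the subset sums of $k$ nonzero residues lie in one class modulo $p$.

For (3), the law of $\xi_i$ is a mixture of uniform laws on pairs, so we may assume that each $\xi_i$ is uniform on a pair. Fourier inversion and H\"older's inequality give
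$$
\rho\le\frac1p\sum_{t=0}^{p-1}|\cos(\pi t/p)|^k\le\frac1p+2\int_0^\infty e^{-k\pi^2y^2/2}\,dy\le\frac1p+k^{-1/2}.\qedhere
$$
\end{proof}

\begin{lem}\label{lem:expose}
Let $V_0\supseteq\dots\supseteq V_t$ be random subspaces adapted to a filtration $(\mc F_s)$, with $\dim V_0\le D$. Let $\theta\ge1$, and let $w_s\in[0,\theta]$ be $\mc F_{s-1}$-measurable with $w_s\bP(V_s=V_{s-1}\mid\mc F_{s-1})\le1$. Then for $0<z\le1$,
$$
\bE(w_1\cdots w_t)\le(\theta/z)^D(1+z)^t.
$$
\end{lem}

\begin{proof}
Put $Z_s=w_s$ if $V_s=V_{s-1}$, and $Z_s=z$ otherwise. Then $\bE(Z_s\mid\mc F_{s-1})\le1+z$. The dimension drops at most $D$ times, so $\prod w_s\le(\theta/z)^D\prod Z_s$.
\end{proof}

\subsection{Rank and matching number}

The next lemma combines two known ideas. One is the agreement of spectral and matching measures at large girth (see \cite{ACFK16,BLS13}). The other is L\"uck's use of integrality to bound the number of small eigenvalues \cite{Luc94}.

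\begin{lem}\label{lem:rank}
For all $d,K\ge1$ and $\epsilon>0$ there are $g$ and $p_1$ with the following property. Let $B$ be an integer matrix with $s$ columns and entries of absolute value at most $K$. Suppose that the bipartite graph of its nonzero entries has maximum degree at most $d$, girth at least $g$, and a matching that covers all columns. Then $\rank_{\fp}B\ge(1-\epsilon)s$ for all $p\ge p_1$.
\end{lem}

\begin{proof}
Put $C=4d^2K^2$ and write
$$
\det(I+tB^TB)=\prod_{i=1}^s(1+\alpha_it),\qquad \sum_{\mc M}t^{|\mc M|}\prod_{e\in\mc M}B_e^2=\prod_{i=1}^s(1+\beta_it),
$$
where $\mc M$ runs over all matchings. We have $\alpha_i\in[0,C]$. By the theorem of Heilmann and Lieb \cite{HL72} on the zeros of weighted matching polynomials, also $\beta_i\in[0,C]$. The product $\prod\beta_i$ is a positive integer. Hence for $0<\gamma<1$, at most $s\log C/\log(1/\gamma)$ of the $\beta_i$ are less than $\gamma$.

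Let $2k<g$. A square submatrix of size at most $k$ supports at most one perfect matching. By the Cauchy--Binet formula, the two polynomials agree up to degree $k$, so the $\alpha_i$ and the $\beta_i$ have the same first $k$ power sums. Therefore
$$
s-\rank_{\bQ}B\le\sum_i(1-\alpha_i/C)^k=\sum_i(1-\beta_i/C)^k\le s\left(\frac{\log C}{\log(1/\gamma)}+(1-\gamma/C)^k\right).
$$
Choose $\gamma$, and then $k$ and $g$, to make this at most $\epsilon s/2$.

Finally, a nonzero minor of size $\rank_\bQ B$ has absolute value at most $C^s$, and it is divisible by $p^{\rank_\bQ B-\rank_{\fp}B}$. So $p_1=C^{2/\epsilon}$ suffices.
\end{proof}

\section{A criterion for convergence to CL}\label{Sec3}

In this section $\Gamma_n$ is any sequence of patterns of degree at least $2$. The set $\Xi$ has at least two elements, which are distinct modulo $p$. We let $X=X_n=M_n+X(\Gamma_n,\Xi)$, where $M_n$ is an arbitrary deterministic matrix over $\zp$. We write $\xi_{ij}\in\Xi$ for the random variable on the edge $ij$.

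A \emph{site} is a triple $(i,j,j')$, where $i$ is a row and $j,j'$ are distinct neighbors of $i$. By regularity, each coordinate of a uniformly random site is uniform. Random sites $s_a=(i_a,j_a,j'_a)$ are always taken uniform, and independent of one another and of $X$.

\begin{defn}\label{def:deloc}
Let $\kappa>0$. The sequence $X_n$ is \emph{$\kappa$-delocalized} if, for every fixed $m$ and random sites $s_1,\dots,s_m$, the following holds with high probability. Every nonzero $x\in\fp^n$ such that
$$
\supp(Xx)\subseteq\{i_1,\dots,i_m\}\quad\text{or}\quad\supp(X^Tx)\subseteq\{j_1,j_1',\dots,j_m,j_m'\}
$$
has weight at least $(1/2+\kappa)n$.
\end{defn}

\begin{thm}\label{thm:criterion}
If $X_n$ is $\kappa$-delocalized for some $\kappa>0$, then $\cok(X_n)$ converges to CL.
\end{thm}

We assume $\kappa$-delocalization for the rest of the section.

\subsection{A stationary chain}

Fix a permutation $\sigma$ of $\Xi$ consisting of a single cycle. The \emph{step} at a site $(i,j,j')$ replaces $\xi_{ij}$ by $\sigma(\xi_{ij})$. It changes one entry by a unit, and it preserves the law of $X$. Steps at independent random sites define a stationary Markov chain $(X^{(t)})_{t\in\Z}$ with $X^{(0)}=X$. Put
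$$
q_n=\bP(X\text{ is invertible}),\qquad \alpha_t=\inf\{s\ge0:X^{(t-s)}\text{ is invertible}\}.
$$

\begin{lem}\label{lem:age}
We have $\liminf_n q_n>0$ and $\lim_{L\to\infty}\limsup_n\bP(\alpha_0\ge L)=0$.
\end{lem}

\begin{proof}
Let $k_t$ be the corank of $X^{(t)}$, and let $U$ and $W$ be the supports of the right and left kernels of $X$. Suppose that the first step changes the entry $ij$.

If $j\in U$, apply the new matrix to a kernel vector $x$ with $x_j\ne0$. This shows that the new column space is spanned by the old one and $e_i$. The vector $e_i$ lies outside the old column space exactly when $i\in W$. The same reasoning applies to the transpose, and in any case the corank changes by at most one. Thus
$$
k_1-k_0\le1-\one_{j\in U}-\one_{i\in W}.
$$
Outside an event of probability $o(1)$, the condition $k_0\ge1$ implies $|U|,|W|\ge(1/2+\kappa)n$. So for fixed $L\ge1$,
$$
\bE\big((k_1-k_0)\one_{\alpha_0\ge L}\big)\le-2\kappa\,\bP(\alpha_0\ge L)+o(1).
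$$

We have $k_1\one_{\alpha_0\ge L}=k_1\one_{\alpha_1\ge L+1}$. By stationarity, the left side therefore equals $-\bE(k_0\one_{\alpha_0=L})$. Since $k_0\le\alpha_0$, we get
\begin{equation}\label{eq:age}
2\kappa\,\bP(\alpha_0\ge L)\le L\,\bP(\alpha_0=L)+o(1).
\end{equation}
The case $L=1$ gives $2\kappa(1-q_n)\le q_n+o(1)$. Dividing \eqref{eq:age} by $L$ and summing over $L\le L_1$ gives $2\kappa\,\bP(\alpha_0\ge L_1)\log L_1\le1+o(1)$.
\end{proof}

We record the effect of several steps. Suppose that $X$ is invertible with inverse $G$, and that the first $L$ steps are at sites $s_1,\dots,s_L$ with distinct rows. Put $\delta_t=\sigma(\xi_{i_tj_t})-\xi_{i_tj_t}\in\zp^\times$ and $D=\diag(\delta_1,\dots,\delta_L)$. Let $P$ and $Q$ be the $n\times L$ matrices with columns $e_{i_t}$ and $e_{j_t}$, respectively. Then $X^{(L)}=X+PDQ^T$. Block elimination gives
\begin{equation}\label{eq:B}
\cok(X^{(L)})\cong\cok(B_L),\qquad B_L:=I_L+DQ^TGP=I_L+(\delta_sG_{j_si_t})_{s,t\le L}.
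\end{equation}
If $B_L$ is invertible, then the inverse $G'$ of $X^{(L)}$ satisfies
\begin{equation}\label{eq:resolvent}
G'=G-G'PDQ^TG,\qquad G'P=GPB_L^{-1}.
\end{equation}

\subsection{The inverse matrix}

The main step is the following.

\begin{prop}\label{prop:inverse}
Condition on $X$ being invertible, and let $G=X^{-1}$. For fixed $m$ and random sites $s_1,\dots,s_m$, the matrix $(G_{j_ai_b})_{a,b\le m}$ converges in law to a Haar-random matrix over $\zp$, and it is asymptotically independent of $(\xi_{i_aj_a})_{a\le m}$.
\end{prop}

Throughout this subsection $X$ is conditioned to be invertible. By Lemma \ref{lem:age}, delocalization still holds. Take random sites $s_a$ indexed by the nonzero integers. The sites with negative index are used for testing, and those with positive index drive the chain. Define
$$
Y_{ab}=(Y^1_{ab},Y^2_{ab})=(G_{j_ai_b},G_{j_a'i_b})\in\zp^2,\qquad\lambda_a=(\xi_{i_aj_a},\xi_{i_aj_a'})\in\Xi^2.
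$$
By compactness, it is enough to prove the proposition along a subsequence on which this array converges in law. From now on $(Y,\lambda)$ denotes the limit.

The law of $(Y,\lambda)$ is invariant under permutations of the indices. By the Aldous--Hoover theorem \cite[Theorem 7.22]{Kal05}, we may assume that there are independent variables $\omega$, $\zeta_a$ and $\zeta_{\{a,b\}}$, those of each kind identically distributed, and measurable functions $F,F_0$ such that
$$
Y_{ab}=F(\omega,\zeta_a,\zeta_b,\zeta_{\{a,b\}})\quad(a\ne b),\qquad(Y_{aa},\lambda_a)=F_0(\omega,\zeta_a).
$$
The law is also invariant under exchanging $j_a$ and $j_a'$ for any set of indices $a$. We may therefore make these exchanges according to independent fair coins, and include the coins in the $\zeta_a$. This gives a representation with the following property.
\begin{itemize}
\item[(S)] Each $\zeta_a$ contains an independent fair coin. Turning it over exchanges the two coordinates of $\lambda_a$ and of every $Y_{ab}$, and changes nothing else.
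\end{itemize}

In the limit we define $\delta_t$ from $\lambda_t$ as before, and we put $B_L=I_L+(\delta_sY^1_{st})_{1\le s,t\le L}$. For $N\ge1$, let $\tau=\tau_N\ge N$ be the $N$-th positive integer $L$ for which $B_L$ is invertible. Let $A$ be a finite set of negative indices. Following \eqref{eq:resolvent}, we define, for $a,b\in A$ and in each of the two coordinates,
\begin{equation}\label{eq:update}
(Y'_{at})_{1\le t\le\tau}=(Y_{at})_{1\le t\le\tau}\,B_\tau^{-1},\qquad Y'_{ab}=Y_{ab}-\sum_{t=1}^{\tau}Y'_{at}\,\delta_t\,Y^1_{tb}.
\end{equation}

\begin{lem}\label{lem:limit}
The limiting array has the following properties.
\begin{enumerate}
\item $\tau<\infty$ almost surely, and $(Y'_{ab},\lambda_a)_{a,b\in A}$ has the same law as $(Y_{ab},\lambda_a)_{a,b\in A}$.
\item Let $c_a\in\zp^2$ $(a\in A)$ be vectors, not all divisible by $p$. With probability tending to $1$ as $N\to\infty$, the sum $\sum_ac_a\cdot Y'_{at}$ is a unit for at least $(1/2+\kappa/2)\tau$ of the indices $1\le t\le\tau$.
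\item For distinct $b,b',t$, almost surely $\bP(Y^1_{tb}\not\equiv Y^1_{tb'}\bmod p\mid\omega,\zeta_b,\zeta_{b'})\ge1/2+\kappa$.
\end{enumerate}
\end{lem}

\begin{proof}
First let $n$ be finite, and let $\tau$ be the time of the $N$-th return of the chain to the invertible matrices. Kac's formula gives $\bE\tau\le N/q_n$, which is bounded as $n\to\infty$.

The probability of a given trajectory $(X;s_1,\dots,s_\tau)$ depends only on its length. Reading trajectories backwards is a length-preserving bijection onto the corresponding trajectories of the chain defined by $\sigma^{-1}$. Hence $(X^{(\tau)};s_\tau,\dots,s_1)$ is distributed as a trajectory of the latter chain, started from a copy of $X$ and stopped at its $N$-th return. In particular, $X^{(\tau)}$ has the same law as $X$.

For each fixed $L$, the sites indexed by $A\cup\{1,\dots,L\}$ have distinct rows and columns with high probability. When they do, and $\tau=L$, the labels $\lambda_a$ $(a\in A)$ are unchanged and \eqref{eq:update} describes the inverse of $X^{(\tau)}$. In terms of the array, the event $\{\tau=L\}$ is open and closed, and \eqref{eq:update} is continuous on it. As $\tau$ is tight, we can pass to the limit. This proves (1).

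By delocalization, the row vector $\sum_a(c_a^1e_{j_a}+c_a^2e_{j_a'})^TG$ has weight at least $(1/2+\kappa)n$ modulo $p$, with high probability. Consider the event that, for some $L\ge N$, fewer than $(1/2+\kappa/2)L$ of $i_1,\dots,i_L$ lie in its support. By Hoeffding's inequality, this has probability at most $\sum_{L\ge N}e^{-\kappa^2L/2}+o(1)$. Applying this to the reversed trajectory and letting $n\to\infty$ proves (2).

Similarly, $G(e_{i_b}-e_{i_{b'}})$ has weight at least $(1/2+\kappa)n$ modulo $p$, with high probability. So in the limit, the proportion of $1\le t\le L$ with $Y^1_{tb}\not\equiv Y^1_{tb'}$ exceeds any number below $1/2+\kappa$, with probability tending to $1$ as $L\to\infty$. By the law of large numbers, this proportion converges to the conditional probability in (3).
\end{proof}

The next lemma turns a small amount of conditional randomness into exact cancellation. Fix $k\ge1$ and put $\chi(y)=\exp(2\pi i(y\bmod p^k)/p^k)$. Let
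$$
\Phi=\sum_{a,b\in A}C_{ab}\cdot Y_{ab},\qquad C_{ab}\in\zp^2,
$$
and let $b_0\in A$ be an index such that the vectors $C_{ab_0}$ $(a\in A)$ are not all divisible by $p$. We consider two situations, and in each we define an auxiliary variable $O_t$ for $t\ge1$.
\begin{itemize}
\item[(I)] $C_{b_0b}=0$ for all $b$. We put $O_t=0$.
\item[(II)] The second coordinate of $C_{b_0b}$ is zero for all $b$. We put $O_t=Y^1_{b_0t}\bmod p^k$.
\end{itemize}
Call $t\ge1$ \emph{$\gamma$-free} if the conditional law of $Y^1_{tb_0}\bmod p^k$ given $(\omega,\zeta_{b_0},\zeta_t,O_t)$ has no atom of mass greater than $1-\gamma$. Call $t$ \emph{free} if it is $\gamma$-free for some $\gamma>0$.

\begin{lem}\label{lem:mix}
In either situation, suppose that $\bP(t\text{ is free}\mid\omega,\zeta_{b_0})\ge1/2$ almost surely. Then $\bE(\chi(\Phi)f)=0$ for every function $f$ of $(\lambda_a)_{a\in A}$.
\end{lem}

\begin{proof}
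We may assume that $|f|\le1$. By Lemma \ref{lem:limit}(1), for every $N$ the expectation is unchanged if we replace $\Phi$ by
$$
\Phi'=\Phi-\sum_{b\in A}\sum_{t=1}^\tau w_{bt}\,\delta_t\,Y^1_{tb},\qquad w_{bt}=\sum_{a\in A}C_{ab}\cdot Y'_{at}.
$$
Let $\mc F$ be generated by the $O_t$ and by all variables of the representation except the $\zeta_{\{b_0,t\}}$ with $t\ge1$. Then $\tau$, $B_\tau$, $\delta_t$, $f$, $\Phi$ and the $Y^1_{tb}$ with $b\ne b_0$ are $\mc F$-measurable. So are all the $w_{bt}$ modulo $p^k$, by the first formula in \eqref{eq:update} and the choice of $O_t$.

Given $\mc F$, the variables $Y^1_{tb_0}$ $(t\ge1)$ are independent, and their laws modulo $p^k$ are those in the definition of freeness. Hence
\begin{equation}\label{eq:product}
|\bE(\chi(\Phi)f)|\le\bE\prod_{t=1}^\tau\big|\bE\big(\chi(w_{b_0t}\,\delta_t\,Y^1_{tb_0})\mid\mc F\big)\big|.
\end{equation}
If $t$ is $\gamma$-free and $w_{b_0t}$ is a unit, then the $t$-th factor is at most $1-c$ for some $c=c(\gamma,p^k)>0$, because $\chi$ is injective on $\Z/p^k\Z$.

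Choose a measurable $\gamma=\gamma(\omega,\zeta_{b_0})>0$ such that, given $(\omega,\zeta_{b_0})$, each $t$ is $\gamma$-free with probability at least $1/2-\kappa/8$. These events are conditionally independent and equally likely, and $\tau\ge N$. By the strong law of large numbers, at least $(1/2-\kappa/4)\tau$ of the indices $t\le\tau$ are $\gamma$-free, with probability tending to $1$ as $N\to\infty$.

Combining this with Lemma \ref{lem:limit}(2), we find that at least $\kappa N/4$ factors in \eqref{eq:product} are at most $1-c$, with probability tending to $1$. So the right side of \eqref{eq:product} tends to zero. The left side does not depend on $N$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:inverse}]
{\bf Step 1: the entries are not determined by $\omega$ and the $\zeta_a$.} Fix $\omega$. Let $\phi_\zeta(z)\in\fp$ be the value of $Y^1_{tb}\bmod p$ if this is almost surely constant given $\omega$, $\zeta_b=\zeta$ and $\zeta_t=z$. Otherwise put $\phi_\zeta(z)=*$.

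The measurable maps to $\fp\cup\{*\}$ form a separable metric space, the distance being the measure of the set where two maps differ. So for almost every $\zeta$, the set of $\zeta'$ with $\phi_{\zeta'}$ within distance $\kappa$ of $\phi_\zeta$ has positive measure. Choose such a $\zeta'$ for which Lemma \ref{lem:limit}(3) holds at $(\zeta_b,\zeta_{b'})=(\zeta,\zeta')$. The set where $\phi_\zeta=\phi_{\zeta'}\ne*$ then has measure at most $1/2-\kappa$. Hence $\phi_\zeta=*$ on a set of measure at least $1/2$. This verifies the hypothesis of Lemma \ref{lem:mix} in situation (I).

{\bf Step 2: for $a\ne b$, the vector $Y_{ab}$ is Haar-random in $\zp^2$ given $(\omega,\zeta_a,\zeta_b)$.} Every nontrivial continuous character of $\zp^2$ has the form $y\mapsto\chi(C\cdot y)$, for some $k$ and some $C$ not divisible by $p$. Put $W_\omega(\zeta_a,\zeta_b)=\bE(\chi(C\cdot Y_{ab})\mid\omega,\zeta_a,\zeta_b)$. Take four distinct negative indices, and apply Lemma \ref{lem:mix} in situation (I), with $b_0=b$, to
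$$
\Phi=C\cdot(Y_{ab}-Y_{a'b}+Y_{a'b'}-Y_{ab'}).
$$
This gives
$$
0=\bE\chi(\Phi)=\bE\left|\int W_\omega(\zeta_a,z)\overline{W_\omega(\zeta_{a'},z)}\,dz\right|^2,
$$
where $dz$ is the law of $\zeta_b$. So the integral operator with kernel $W_\omega$ satisfies $W_\omega W_\omega^*=0$ almost surely, and hence $W_\omega=0$.

{\bf Step 3: the joint law.} We verify the hypothesis of Lemma \ref{lem:mix} in situation (II). Condition on $(\omega,\zeta_{b_0},\zeta_t)$. By Step 2, $O_t$ is uniform on $p^k$ values, and $Y_{tb_0}\bmod p^k$ is uniform on $p^{2k}$ values. Given also $O_t$, the atoms of $Y_{tb_0}\bmod p^k$ therefore have mass at most $p^{-k}\le1/2$. It follows that at least one of its two coordinates has no atom of mass greater than $3/4$.

By (S), the coin in $\zeta_t$ exchanges these coordinates and does not affect $O_t$. So, given $(\omega,\zeta_{b_0})$, the index $t$ is $\frac14$-free with probability at least $1/2$.

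Lemma \ref{lem:mix} now shows that every nontrivial character of the matrix $(Y^1_{ab})_{a,b\in A}$, diagonal included, is orthogonal to every function of $(\lambda_a)_{a\in A}$. This is the assertion.
\end{proof}

\subsection{Proof of Theorem \ref{thm:criterion}}

Let $Z_1,Z_2,\dots$ be the upper left corners of an infinite Haar-random matrix over $\zp$, and let $Z_0$ be the empty matrix. For $L\ge0$, let $u_L$ be the probability that none of $Z_1,\dots,Z_L$ is invertible. Let $u_L(H)$ be the probability that this happens and $\cok(Z_L)\cong H$.

Pass to a subsequence along which $q_n\to q$. We return to the unconditioned chain. By stationarity, \eqref{eq:B} and Proposition \ref{prop:inverse},
$$
\bP(\alpha_0=L)\to qu_L,\qquad\bP(\alpha_0=L,\ \cok(X)\cong H)\to qu_L(H).
$$
Lemma \ref{lem:age} allows us to sum over $L$, so
\begin{equation}\label{eq:sum}
1=q\sum_{L\ge0}u_L,\qquad\bP(\cok(X)\cong H)\to q\sum_{L\ge0}u_L(H).
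\end{equation}

If $Z_r$ is invertible, then its Schur complement in the infinite matrix is again Haar-random. Decomposing according to the last invertible corner of $Z_m$ gives
$$
\bP(\cok(Z_m)\cong H)=\sum_{L=0}^m u_L(H)\prod_{i=1}^{m-L}(1-p^{-i}),\qquad 1=\sum_{L=0}^m u_L\prod_{i=1}^{m-L}(1-p^{-i}).
$$
Let $m\to\infty$. By Theorem \ref{thm:FW} and dominated convergence, $\sum_Lu_L(H)=1/|\Aut(H)|$ and $\sum_Lu_L=1/c_p$. Now \eqref{eq:sum} gives $q=c_p$ and the required limit. \qed

\section{Proof of Theorem \ref{thm:main}}\label{Sec4}

\subsection{Supports of solutions}\label{Sub41}

This subsection is also used in Section \ref{Sec5}. Let $\Gamma=\Gamma_n$ have fixed degree $d\ge3$ and girth at least $\ell:=5\log_2\log n$. Let $X=X(\Gamma,\Xi)$, and suppose that the elements of $\Xi$ are distinct and nonzero modulo $p$.

Fix $m$. Let $E$ be a deterministic set of at most $m$ rows, no three of which lie in a ball of radius $\ell$. A \emph{solution} is a nonzero $x\in\fp^n$ killed by all rows outside $E$. To prove $\kappa$-delocalization, it suffices to show that
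\begin{equation}\label{eq:goal}
\bP\big(\text{there is a solution of weight at most }(1/2+\kappa)n\big)\to0\quad\text{uniformly in }E.
\end{equation}
Indeed, the rows of boundedly many random sites are at mutual distance more than $2\ell+2$ with high probability. So both exceptional sets in Definition \ref{def:deloc} have the required form, and all our hypotheses are invariant under transposition.

For a set $S$ of columns, let $\Gamma_S$ be the subgraph induced on $S\cup N(S)$. We call $S$ \emph{connected} if $\Gamma_S$ is connected. The restriction of a solution to a connected component of its support is again a solution.

\begin{lem}\label{lem:branch}
Let $S$ be the support of a solution, and let $r\ge1$ be an integer with $4r<\ell$. Then every ball of radius $2r$ in $\Gamma_S$ centered in $S$ contains at least $2^{r-1}$ columns. In particular, for large $n$ we have $|S|\ge s_0:=\frac14(\log n)^{5/4}$.
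\end{lem}

\begin{proof}
In $\Gamma_S$, every column has degree at least $3$. Every row outside $E$ has degree at least $2$, because the entries are units. The non-backtracking walks of length at most $2r$ from the center have distinct endpoints, and at most two of these lie in $E$.

Let $a_k$ be the number of such walks of length $2k$, and let $b_k$ be the number of length $2k-1$ that end in $E$. Then $a_1\ge3-b_1$, $a_{k+1}\ge2a_k-b_{k+1}$ and $\sum_{k\le r}b_k\le2$. Hence $a_r\ge2^{r-1}$. For the last claim, take $r=\lceil\ell/4\rceil-1$.
\end{proof}

\subsection{Auxiliary results}

For the rest of this section we assume the hypotheses of Theorem \ref{thm:main}, and that $p>d$. For $0<\eta<1$, put $L_\eta=\lceil1/(h\eta)\rceil$ and $Q_\eta=d^{4L_\eta+1}$. A set of rows is \emph{$\eta$-separated} if its elements are at mutual distance more than $4L_\eta$. A ball of radius $4L_\eta$ has at most $Q_\eta$ vertices.

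\begin{lem}\label{lem:nullity}
Let $\epsilon>0$. If $p$ and $n$ are large in terms of $d,\Xi,\epsilon$, then the following hold for every choice of the entries of $X$.
\begin{enumerate}
\item The corank of $X$ is at most $\epsilon n$.
\item Let $T$ be an $\eta$-separated set of rows, and let $R$ be a set of at most $(1-\eta)n$ columns. The vectors supported in $R$ and killed by all rows outside $T\cup E$ form a space of dimension at most $\epsilon|R|+m$.
\end{enumerate}
\end{lem}

\begin{proof}
A regular bipartite graph has a perfect matching, so (1) follows from Lemma \ref{lem:rank}. For (2), by the same lemma and Hall's theorem, it suffices to prove that $|N(S)\setminus T|\ge|S|$ for every nonempty connected $S\subseteq R$.

Expansion gives $|N(S)|-|S|\ge h\eta|S|>0$. This settles the case $|T\cap N(S)|\le1$. Otherwise, from each row of $T\cap N(S)$ follow a path in $\Gamma_S$ to another such row. Its first $2L_\eta$ steps visit $L_\eta$ columns. By separation, these sets of columns are disjoint for different starting rows. Thus $|T\cap N(S)|\le|S|/L_\eta\le h\eta|S|$.
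\end{proof}

Put $\theta_0=1$, and for $k\ge1$ put
$$
\theta_k=3\quad\text{if }|\Xi|\ge3,\qquad\theta_k=2^k\Big/\binom{k}{\lfloor k/2\rfloor}\quad\text{if }|\Xi|=2.
$$
This sequence is nondecreasing, and $\theta_1\ge2$. For a vector $x$ and a set $T$ of rows, let
$$
k_i(x)=|N(i)\cap\supp x|,\qquad\Theta_T(x)=\prod_{i\in T}\theta_{k_i(x)}.
$$

\begin{lem}\label{lem:theta}
Let $V\subseteq\fp^n$ be a subspace of dimension at most $D$ that is independent of the rows in $T$. Then for $0<z\le1$,
$$
\bE\max\{\Theta_T(x):x\in V\text{ is killed by all rows in }T\}\le(\theta_d/z)^D(1+z)^{|T|}.
$$
\end{lem}

\begin{proof}
Expose the rows of $T$ in turn, and let $V_s\subseteq V$ be the subspace killed by the first $s$ of them. Suppose that the $s$-th row has $k$ neighbors in $\supp V_{s-1}$, and put $w_s=\theta_k$. Since $p>d$, some vector of $V_{s-1}$ is nonzero at all $k$ of these columns. By Lemma \ref{lem:LO}, the conditional probability that $V_s=V_{s-1}$ is at most $1/w_s$. Every $x$ in the final subspace satisfies $\Theta_T(x)\le\prod w_s$, so Lemma \ref{lem:expose} applies.
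\end{proof}

The next lemma is the only place where signs require $d\ge5$.

\begin{lem}\label{lem:gain}
There is $\Lambda=\Lambda(h,\Xi)>2$ such that every $x$ of weight $w\le2n/3$ satisfies $\sum_i\theta_{k_i(x)}\ge n+\Lambda w$, where the sum is over all rows.
\end{lem}

\begin{proof}
If $|\Xi|\ge3$, the sum is $n+2|N(\supp x)|\ge n+(2+h)w$. If $|\Xi|=2$, the values of $\theta_k-1$ for $k=1,\dots,5$ are $1,1,\frac53,\frac53,\frac{11}5$. Since $d\ge5$, it follows that $\theta_k-1\ge\frac{25}{12}\cdot\frac kd$ for all $0\le k\le d$. As $\sum_ik_i(x)=dw$, we can take $\Lambda=25/12$.
\end{proof}

\subsection{Sparse solutions}

\begin{prop}\label{prop:sparse}
There is $\delta=\delta(d,h)>0$ such that, if $p$ is large in terms of $d,h,\Xi$, then with high probability there is no solution of weight at most $\delta n$.
\end{prop}

\begin{proof}
Let $Q=Q_{1/2}$. By greedy coloring, partition the rows into at most $Q$ classes, each $\frac12$-separated. Choose an integer $r$ so large that
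$$
d^{(8r+3)2^{2-r}}\le2^{1/(8Q)},
$$
and put $K=d^{4r+1}$ and $\delta=1/(2K)$. It suffices to exclude solutions whose support $S$ is connected and has size $s\in[s_0,\delta n]$.

We first cover these supports by few sets. Let $Z\subseteq S$ be a maximal set whose elements are at mutual distance more than $4r$ in $\Gamma_S$. By Lemma \ref{lem:branch}, $|Z|\le2^{1-r}s$. By maximality, $S$ is contained in the set $R$ of columns within distance $4r$ of $Z$ in $\Gamma$. We have $|R|\le Ks\le n/2$.

Since $S$ is connected, $Z$ becomes connected when columns at distance at most $8r+2$ are joined. Traversing a spanning tree lists $Z$ by a starting point and $2\lfloor2^{1-r}s\rfloor$ jumps of length at most $8r+2$, where jumps of length zero are allowed. So $R$ belongs to a deterministic family $\mc R_s$ of at most $n2^{s/(8Q)}$ sets, each of size at most $Ks$.

For large $n$ we have $|N(S)\setminus E|\ge s-m\ge s/2$. So some class $T$ contains at least $s/(2Q)$ rows of $N(S)\setminus E$. Put $T'=(T\cap N(R))\setminus E$. Then $|T'|\le dKs$, and our solution $x$ satisfies $\Theta_{T'}(x)\ge2^{s/(2Q)}$.

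Now fix $R\in\mc R_s$ and $T$. Let $V$ be the space of vectors supported in $R$ and killed by all rows outside $T\cup E$. It is independent of the rows in $T'$, and $\dim V\le\epsilon Ks+m$ by Lemma \ref{lem:nullity}. By Lemma \ref{lem:theta} and Markov's inequality, the probability that a solution as above exists for this pair is at most
$$
2^{-s/(2Q)}(\theta_d/z)^{\epsilon Ks+m}(1+z)^{dKs}.
$$
Choose $z$ with $(1+z)^{dK}\le2^{1/(8Q)}$, and then $\epsilon$ with $(\theta_d/z)^{\epsilon K}\le2^{1/(8Q)}$. Neither choice depends on $m$. The total probability is at most
$$
Qn(\theta_d/z)^m\sum_{s\ge s_0}2^{-s/(8Q)},
$$
which tends to zero because $s_0/\log n\to\infty$.
\end{proof}

\subsection{Solutions of linear weight}

Since $\Lambda>2$, we can fix $0<\kappa\le1/6$ with $1/2+\kappa<1-1/\Lambda$. Then $(1+\Lambda u)(1-u)>1$ for all $0<u\le1/2+\kappa$.

\begin{prop}\label{prop:dense}
If $p$ is large in terms of $d,h,\Xi$, then with high probability there is no solution with weight between $\delta n$ and $(1/2+\kappa)n$.
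\end{prop}

\begin{proof}
Choose $0<\eta<1/6$ such that
\begin{equation}\label{eq:eta}
(1+\Lambda u-\eta)\Big(1-\frac{u}{1-\eta}\Big)\ge(1+\eta)^2\qquad\text{for all }u\in[\delta,1/2+\kappa].
\end{equation}
Put $t=\lfloor\eta n/(2Q_\eta\theta_d)\rfloor$. Fix a weight $w=un$ in the given range, and let $\mc X$ be the set of solutions of weight $w$. A maximum over the empty set is taken to be $0$.

Let $\mc T$ be the set of ordered $\eta$-separated sets of $t$ rows outside $E$. When such a set is chosen one row at a time, at most $Q_\eta t+m$ rows are forbidden at each step. By Lemma \ref{lem:gain}, for large $n$ every $x$ of weight $w$ satisfies
$$
\sum_{T\in\mc T}\Theta_T(x)\ge\big(n+\Lambda w-\theta_d(Q_\eta t+m)\big)^t\ge n^t(1+\Lambda u-\eta)^t.
$$
Since $|\mc T|\le n^t$, there is a deterministic $T\in\mc T$ such that
\begin{equation}\label{eq:lower}
\bE\max_{x\in\mc X}\Theta_T(x)\ge(1+\Lambda u-\eta)^t\,\bP(\mc X\ne\varnothing).
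\end{equation}

We now bound the left side from above. Put $D=\epsilon n+m$, and let $V_0$ be the space killed by all rows outside $T\cup E$. By Lemma \ref{lem:nullity}(1), $\dim V_0\le t+D$. Shrink this space as follows, using new randomness. As long as the current space $V$ has $|\supp V|>(1-\eta)n$, choose $j\in\supp V$ uniformly and replace $V$ by $\{x\in V:x_j=0\}$.

Each step lowers the dimension, so the process stops after at most $t+D$ steps. The final space $V_*$ is independent of the rows in $T$, and $\dim V_*\le D$ by Lemma \ref{lem:nullity}(2). A given vector of weight $w$ in the current space survives the next step with probability at least
$$
\rho:=1-\frac u{1-\eta}\ge\frac15.
$$
Condition on $X$, and apply this to a vector of $\mc X$ that maximizes $\Theta_T$. Together with Lemma \ref{lem:theta} for $z=\eta$, this gives
\begin{equation}\label{eq:upper}
\rho^{t+D}\,\bE\max_{x\in\mc X}\Theta_T(x)\le\bE\max_{x\in\mc X\cap V_*}\Theta_T(x)\le(\theta_d/\eta)^D(1+\eta)^t.
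\end{equation}
By \eqref{eq:eta}, \eqref{eq:lower} and \eqref{eq:upper},
$$
\bP(\mc X\ne\varnothing)\le(5\theta_d/\eta)^{\epsilon n+m}(1+\eta)^{-t}.
$$
If $\epsilon$ is small in terms of $d,h,\Xi$, this is exponentially small in $n$, uniformly in $w$. Summing over $w$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The bounds in Propositions \ref{prop:sparse} and \ref{prop:dense} are uniform in $E$, and the required size of $p$ does not depend on $m$. They give \eqref{eq:goal}. So $X_n$ is $\kappa$-delocalized, and Theorem \ref{thm:criterion} applies.
\end{proof}

\section{Proof of Theorem \ref{thm:odd}}\label{Sec5}

We prove \eqref{eq:goal} with $\kappa=1/10$. The hypothesis on $\Xi$ forces $p\ge3$. Put $\gamma=1/\log d$. Let $S$ be a set of $s=un$ columns, and let $k_i=|N(i)\cap S|$. The spectral hypothesis and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:spectral}
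\sum_i(k_i-du)^2\le\gamma^2d^2s,\qquad|N(S)|\ge\frac{(ds)^2}{\sum_ik_i^2}\ge\frac{s}{u+\gamma^2}.
\end{equation}

Suppose that we have $t$ rows outside $E$, each of which kills any given subspace with support exactly $S$ with probability at most $\rho\le1$. Expose them in turn, starting from $V_0=\fp^S$. Apply Lemma \ref{lem:expose} with weight $1/\rho$ while the current space has support $S$, and weight $0$ afterwards. This gives
\begin{equation}\label{eq:fixedS}
\bP(S\text{ is the support of a solution})\le\rho^{t-s}z^{-s}(1+z)^t.
\end{equation}
By Lemma \ref{lem:LO}(1), we can always use the rows of $N(S)\setminus E$ with $\rho=z=1/2$. The bound is then at most $4^s(3/4)^{|N(S)|-m}$. By Section \ref{Sub41}, we need only consider connected $S$ with $s_0\le s\le3n/5$.

\medskip
{\bf Case I:} $u\le\gamma^2$. By \eqref{eq:spectral}, $|N(S)|\ge\frac12s\log^2d$. Traversing a spanning tree shows that there are at most $nd^{4s}$ connected sets of size $s$. For large $d$ the total probability is $O(n\sum_{s\ge s_0}2^{-s})=o(1)$.

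\medskip
{\bf Case II:} $\gamma^2<u\le1/100$. Now $|N(S)|\ge n/2$. We have $\binom ns4^s\le e^{0.08n}$ and $(3/4)^{n/2}\le e^{-0.14n}$, so the total probability is exponentially small.

\medskip
{\bf Case III:} $1/100<u\le3/5$. By \eqref{eq:spectral}, all but $400\gamma^2n$ rows have $k_i\ge d/200$. We use only these rows.

Suppose first that $p>400$. By averaging, a subspace with support $S$ contains a vector that is nonzero on at least half of $N(i)\cap S$. By Lemma \ref{lem:LO}(3), for large $d$ we may take $\rho=1/200$, $t=\lceil0.9n\rceil$ and $z=1$ in \eqref{eq:fixedS}. The sum over all $S$ is at most $4^n200^{-0.3n}=o(1)$.

Suppose next that $3\le p\le400$. Since $1-1/p-u\ge1/15$, Hoeffding's inequality shows that there are at most $p^ne^{-2n/225}$ vectors of weight $s$. By Lemma \ref{lem:LO}(3), each of them is a solution with probability at most
$$
p^{-n}\,400^{400\gamma^2n+m}\big(1+400\sqrt{200/d}\big)^n.
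$$
For large $d$, the expected number of solutions of weight $s$ is exponentially small.

\medskip
In each case the required size of $d$ is an absolute constant. This proves \eqref{eq:goal}, and Theorem \ref{thm:criterion} finishes the proof. \qed

\section{Failure at smaller girth}\label{Sec6}

A graph has \emph{edge expansion} at least $\iota$ if every set $U$ of at most half of its vertices has at least $\iota|U|$ boundary edges. A uniform spectral gap gives a uniform lower bound on the edge expansion.

In a $d$-regular pattern, the set $S\cup N(S)$ has exactly $d(|N(S)|-|S|)$ boundary edges. It has at least $|S|$ vertices, and its complement has at least $n-|S|$. So a pattern with edge expansion at least $\iota$ is an $(\iota/d)$-expander.

\begin{proof}[Proof of Proposition \ref{prop:girth}]
Let $\Gamma_0$ be a $6$-regular bipartite graph from \cite{LPS88}, with $n_0$ rows. It has logarithmic girth, and its edge expansion is at least an absolute constant $\iota\in(0,1)$. By \cite{ES63}, for a small constant $c_0>0$ there is a $6$-regular graph $F$ with $f\le\frac14\log_2n_0$ edges and girth at least $g=\lfloor c_0\log\log n_0\rfloor$. Let $F'$ be its subdivision, with the vertices of $F$ as columns and the edges of $F$ as rows.

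Put $M=\lfloor\sqrt{n_0}\rfloor$. Take $M$ copies of $F'$, and $M$ more with rows and columns interchanged. Balls of radius $g$ in $\Gamma_0$ have polylogarithmic size, so we can delete $4fM$ edges of $\Gamma_0$ at mutual distance more than $g$. Call the result $\Gamma_1$. Join each vertex of degree $2$ in the copies to four endpoints of deleted edges on the opposite side, using each endpoint once. This gives a $6$-regular pattern $\Gamma$ with $n=(1+o(1))n_0$ rows.

A cycle of $\Gamma$ either lies in $\Gamma_1$, or lies in one copy, or contains a path in $\Gamma_1$ between two distinct endpoints of deleted edges. So $\Gamma$ has girth at least $g$.

Let $U$ be a connected vertex set of $\Gamma_1$ with $|U|\le n_0$. As in the proof of Lemma \ref{lem:nullity}, it meets at most $\max(1,O(|U|/g))$ deleted edges. If $|U|\ge2/\iota$, then $U$ therefore keeps at least $\iota|U|/2$ boundary edges for large $n_0$. If $|U|<2/\iota$, then $U$ spans a tree and the same bound is clear. Hence $\Gamma_1$ has edge expansion at least $\iota/2$.

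Every new vertex is within distance $2$ of $\Gamma_1$, and the degrees are bounded. So every vertex set $U$ of $\Gamma$, with edge boundary $\partial U$, satisfies $|U|=O(|U\cap\Gamma_1|+|\partial U|)$. The same holds for its complement. Thus the edge expansion of $\Gamma$ is bounded below, and $\Gamma$ is an $h$-expander for an absolute constant $h>0$.

Finally, the indicator vector of the columns of a copy of $F'$ lies in the rational kernel of $X(\Gamma,\{\pm1\})$ exactly when, in each of its $f$ rows, the two signs inside the copy are opposite. These $M$ events are independent, and each has probability $2^{-f}\ge n_0^{-1/4}$. With high probability at least one of them occurs.
\end{proof}

\end{document}
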